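\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\CA}{\mathcal A}
\newcommand{\CU}{\mathcal U}
\newcommand{\VC}{\mathcal{VC}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rc}[1]{\|#1\|_{\mathrm{rc}}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\fl}{flux}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[Untwisting cocycle actions of hyperbolic 3-manifold groups]
{Untwisting cocycle actions of hyperbolic\\ 3-manifold groups on type II$_1$ factors}
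\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every free cocycle action of a convex cocompact Kleinian group on a II$_1$ factor can be perturbed to a genuine action. In particular, the fundamental groups of closed hyperbolic 3-manifolds have Popa's vanishing cohomology property.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A cocycle action of a countable group $\Gamma$ on a II$_1$ factor $N$ is a family of automorphisms $\alpha_g$ that satisfies the group law up to inner automorphisms, $\alpha_g\alpha_h=\Ad(v_{g,h})\alpha_{gh}$, where the unitaries $v_{g,h}$ obey a 2-cocycle identity. It is called free if $\alpha_g$ is outer for $g\neq e$. Cocycles appear as soon as an action is cut down by a projection, and every irreducible regular inclusion of separable II$_1$ factors is the crossed product by a free cocycle action. The vanishing cohomology problem asks whether the $\alpha_g$ can be perturbed by inner automorphisms so that the cocycle becomes trivial.

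The answer is positive for finite groups \cite{co,jo,su} and for amenable groups acting on the hyperfinite factor \cite{oc}. Connes and Jones \cite{cj} showed that it can be negative for groups with property (T). Popa \cite{p21} introduced the class $\VC$ of groups for which the answer is positive for every free cocycle action on every II$_1$ factor. He proved that $\VC$ contains the amenable groups and is closed under free products amalgamated over finite subgroups. He also excluded many groups, for instance those without the Haagerup property and those containing an infinite subgroup with non-amenable centralizer. His work leaves open which other groups lie in $\VC$, and we know of no further example in the literature. All of his examples are treeable.

In this work we settle the problem for the fundamental groups of closed hyperbolic 3-manifolds. They are non-amenable and all their $\ell^2$-Betti numbers vanish, so they are not treeable \cite{ga}. They are also one-ended and of cohomological dimension three. We show that they nevertheless belong to $\VC$. The proof covers every \textbf{convex cocompact} group, i.e., every discrete group of isometries of the hyperbolic space $\Hy$ that acts cocompactly on some non-empty closed convex set. This includes the closed hyperbolic surface groups.

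To untwist a cocycle is to solve the relations of $\Gamma$ with homogeneous unitaries of the crossed product. For a closed 3-manifold the unknowns do not outnumber the equations, and the linearized problem is obstructed by a second cohomology class. We write this class as a cup product of two almost closed 1-cochains with values in the 1-forms on the sphere at infinity. We then cancel it with the quadratic variation of a free Brownian perturbation. This step takes place in an ultrapower of $N$ and needs an error that is small in operator norm. A second construction, based on the complementary series of $\mathrm{PSL}_2(\C)$, brings us back from the ultrapower to $N$ with such an error. We alternate the two steps.

The material is arranged as follows. In Sections \ref{sec:unt} and \ref{sec:flux}, we introduce exact and approximate untwistings, together with a scalar invariant called flux. Section \ref{sec:noise} contains the estimates that we need on free stochastic integrals.

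In Section \ref{sec:conn}, we associate with an approximate untwisting an exact cocycle over the action of $\Gamma$ on the sphere at infinity.

In Section \ref{sec:lift}, we show that an untwisting in the ultrapower lifts to approximate untwistings in operator norm.

In Sections \ref{sec:cup} and \ref{sec:nash}, we factor the error as a cup product and we remove it.

Section \ref{sec:proof} combines these results to prove our main theorem:

\begin{thm}\label{thm:main}
Let $\Gamma$ be a convex cocompact group of isometries of $\Hy$, for instance a cocompact lattice in $\mathrm{PSL}_2(\C)$. Then every free cocycle action of $\Gamma$ on a II$_1$ factor can be perturbed to a genuine action, i.e., $\Gamma\in\VC$.
\end{thm}

We do not treat non-uniform lattices, for which the curvature bounds of Section \ref{sec:conn} fail in the cusps. It would be interesting to know whether $\VC$ contains every 3-manifold group that has no subgroup isomorphic to $\mathbb Z\times\mathbb F_2$.

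\section{Cocycle actions}

\subsection{Untwistings}\label{sec:unt}

Let $(\alpha,v)$ be a free cocycle action of a countable group $\Gamma$ on a II$_1$ factor $N$. Its crossed product $(M,\tau)$ is generated by $N$ and by unitaries $U_g$ that implement $\alpha_g$ and satisfy $U_gU_h=v_{g,h}U_{gh}$. The elements of $M_g:=NU_g$ are said to have \textbf{degree} $g$. We have $N'\cap M=\C$, and $\tau$ vanishes on $M_g$ for $g\ne e$. Two projections of $N$ with the same trace are connected by a partial isometry of any given degree. Hence, for a non-zero projection $p\in N$, the inclusion $pNp\subset pMp$ is again the crossed product by a free cocycle action of $\Gamma$.

We fix a free ultrafilter $\omega$ on $\mathbb N$. The elements of degree $g$ in the tracial ultrapower $M^\omega$ are those of $N^\omega U_g$.

\begin{defn}
An \textbf{untwisting} on a projection $p\in N$ is a homomorphism $u:\Gamma\to\CU(pMp)$ such that each $u_g$ has degree $g$. If $p$ is not mentioned, then $p=1$. Untwistings in $M^\omega$ are defined in the same way.
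\end{defn}

Thus $\Gamma\in\VC$ means that every free cocycle action of $\Gamma$ has an untwisting.

\begin{lem}\label{lem:induce}
\begin{enumerate}
\item If a finite index subgroup of $\Gamma$ lies in $\VC$, then $\Gamma\in\VC$.
\item If $\Gamma$ has a free normal subgroup with amenable quotient, then there is an untwisting in $M^\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda$ be the subgroup in question. Let $\gamma_1,\dots,\gamma_k$ represent distinct cosets in $\Gamma/\Lambda$, and let $p\in N$ be a projection of trace $1/k$. The restriction of the cocycle action to $\Lambda$ has an untwisting $u'$ on $p$: by assumption in (1), and by lifting a free basis in (2). Choose $z_i\in M_{\gamma_i}$ with $z_i^*z_i=p$ and $\sum_iz_iz_i^*=1$. For every $g\in\Gamma$ there is a unitary $u_g\in M_g$ such that
\[
u_gz_i=z_ju'_\lambda\quad\text{whenever}\quad g\gamma_i=\gamma_j\lambda,\ \lambda\in\Lambda .
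\]
Then $u_gu_hz_i=u_{gh}z_i$ provided that $h\gamma_i\Lambda$ and $gh\gamma_i\Lambda$ are among the chosen cosets. Take all the cosets in (1), and a F{\o}lner sequence in (2).
\end{proof}

We shall use Popa's theorem on free independence \cite{p95,p14} in the following form.

\begin{thm}\label{thm:popa}
If $N\subset M$ is an irreducible inclusion of II$_1$ factors, then $N^\omega$ contains a Haar unitary that is free from any given separable von Neumann subalgebra of $M^\omega$.
\end{thm}

\subsection{Defect and flux}\label{sec:flux}

\begin{notat}
Until the end of Section 3, $\Gamma$ is a torsion-free convex cocompact subgroup of $G:=\mathrm{PSL}_2(\C)$. It is word-hyperbolic, so we can fix a ball $B\subset\Gamma$ for a word metric whose Rips complex is contractible. Put
\[
B^{(2)}:=\{(g,h):g,h,gh\in B\}.
\]
Constants denoted by $C$ or hidden in $O(\cdot)$ depend only on $\Gamma\subset G$ and $B$. For operators, $O(\cdot)$ refers to the operator norm.
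\end{notat}

The set $B$ and the relations indexed by $B^{(2)}$ present $\Gamma$. Moreover, the finite-dimensional space $H^2(\Gamma,\R)$ is the space of functions $B^{(2)}\to\R$ that satisfy the cocycle identity wherever it makes sense, modulo coboundaries of functions $B\to\R$. We give it the quotient $|\cdot|$ of the supremum norm.

\begin{defn}
An \textbf{approximate untwisting} on $p$ is a family $u=(u_g)_{g\in B}$ of unitaries of $pMp$ such that $u_g$ has degree $g$. Its \textbf{defect} is
\[
\df(u):=\max_{(g,h)\in B^{(2)}}\|u_gu_h-u_{gh}\|.
\]
If $\df(u)<1/10$, its \textbf{flux} $\fl(u)\in H^2(\Gamma,\R)$ is the class of
\[
(g,h)\mapsto-i\tau(\log(u_gu_hu_{gh}^*)),
\]
where the logarithm is taken in $pMp$ and $\tau$ is the trace of $M$. The same definitions apply in $M^\omega$.
\end{defn}

The flux is a tracial version of Kazhdan's winding number \cite{kz}. For unitaries near $1$ we have $\frac{d}{dt}\tau(\log x)=\tau(\dot xx^{-1})$. It follows that $\tau\circ\log$ is additive near $1$, which gives the cocycle identity. It also follows that the flux is constant along smooth paths of defect less than $1/10$. Clearly the flux is additive under orthogonal sums, and
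\begin{equation}\label{eq:flux}
|\fl(u)|\le C\max_{(g,h)\in B^{(2)}}\|u_gu_h-u_{gh}\|_1 .
\end{equation}

\subsection{Free stochastic integrals}\label{sec:noise}

Let $Q\subset N^\omega$ be a separable von Neumann subalgebra that contains the $v_{g,h}$ and is normalized by the $U_g$. By repeated use of Theorem \ref{thm:popa}, there is a free family $(S_i(t))_{i\in\mathbb N}$ of free Brownian motions in $N^\omega$ that is free from the algebra generated by $Q$ and the $U_g$. Since $\tau(U_\gamma^*QU_{\gamma'})=0$ for $\gamma\ne\gamma'$, the processes
\[
S_a(t):=U_\gamma S_i(t)U_\gamma^*,\qquad a=(\gamma,i)\in\Gamma\times\mathbb N,
\]
form again a free family of free Brownian motions, free from $Q$. Let $Q_t$ be generated by $Q$ and the $S_a(t')$, $t'\le t$. It is normalized by the $U_g$.

Write $(x\otimes y)\#z:=xzy$. For an interval $I=[t,t']$ and a finitely supported row $R=(R_a)$ with entries in the algebraic tensor product of $Q_t$ and $Q_t^{op}$, put
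\[
R\#S(I):=\sum_aR_a\#(S_a(t')-S_a(t)),\qquad \|R\|:=\Big\|\sum_aR_aR_a^*\Big\|_{\min}^{1/2}.
\]

\begin{defn}
A \textbf{noise of size $\sigma$} on $I$ is a norm limit of finite sums $\sum_jR^j\#S(I_j)$, where the $I_j\subset I$ do not overlap and $\sum_j\|R^j\|^2|I_j|\le\sigma^2$.
\end{defn}

Sizes are subadditive, and their squares add over non-overlapping intervals. If we multiply a noise on $[t,t']$ on either side by $x\in Q_t$, its size is multiplied by $\|x\|$. For one Brownian motion, the next lemma is due to Biane and Speicher \cite{bs}. We repeat their argument in order to keep track of the row norm.

\begin{lem}\label{lem:noise}
\begin{enumerate}
\item A noise of size $\sigma$ has norm at most $6\sigma$.
\item Let $X=R\#S(I)$ and $X'=R'\#S(I)$. Then
\[
XX'^*-|I|\,(\id\otimes\tau)\Big(\sum_aR_aR_a'^*\Big)
\]
is a noise on $I$ of size $12|I|\,\|R\|\,\|R'\|$.
\end{enumerate}
\end{lem}

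\begin{proof}
(1) Taking adjoints corresponds to the antilinear $*$-automorphism $x\otimes y\mapsto y^*\otimes x^*$, which preserves the row norm. So it suffices to prove the bound $2\sqrt2\,\sigma$ for a finite sum whose rows are fixed by this map. Let $Z_t$ be the sum stopped at time $t$, let $R(t)$ be the row in use at time $t$, and put $m_k=\tau(Z_t^k)$. Integration by parts for semicircular families gives
\[
\dot m_{2n}=n\,(\tau\otimes\tau)\Big(\sum_{k+l=2n-2}(Z_t^k\otimes Z_t^l)\sum_aR_a(t)R_a(t)^*\Big).
\]
The polynomial $\sum_{k+l=2n-2}x^ky^l$ is non-negative on $\R^2$. For odd $k,l$, the Cauchy--Schwarz inequality gives $2|m_km_l|\le m_{k-1}m_{l+1}+m_{k+1}m_{l-1}$. Hence
\[
\dot m_{2n}\le2n\|R(t)\|^2\sum_{k+l=n-1}m_{2k}m_{2l}.
\]
By induction on $n$, the even moments are bounded by those of a semicircular element of variance $2\sigma^2$.

(2) Divide $I$ into $n$ equal parts and write accordingly $X=\sum_kX_k$, $X'=\sum_kX'_k$. By (1), the sums of $X_kX_l'^*$ over $k<l$ and over $k>l$ are noises of size $6|I|\,\|R\|\,\|R'\|$. The terms $X_kX_k'^*$ are free with amalgamation over $Q_t$, where $t=\min I$, and their norms are of order $1/n$. By Voiculescu's inequality in its amalgamated form \cite{ju}, their sum converges in norm to its conditional expectation onto $Q_t$. This expectation is $|I|(\id\otimes\tau)(\sum_aR_aR_a'^*)$.
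\end{proof}

By (1), the definition of $R\#S(I)$ and both assertions extend to the completion of the space of rows.

\subsection{Connections and boundary cocycles}\label{sec:conn}

Fix $o\in\Hy$. We give the sphere at infinity $\Sp$ the round metric seen from $o$, with positive Laplacian $\Delta$. The stabilizer in $G$ of a point of $\Sp$ is amenable, so the action of $\Gamma$ on $\Sp$ is topologically amenable \cite{ar}. Thus for every $\delta>0$ there are non-negative $m_\gamma\in C(\Sp)$, all but finitely many equal to zero, such that
\begin{equation}\label{eq:amen}
\sum_{\gamma\in\Gamma}m_\gamma^2=1,\qquad \sum_{\gamma\in\Gamma}|m_{g\gamma}(g\xi)-m_\gamma(\xi)|^2\le\delta^2,\qquad g\in B,\ \xi\in\Sp .
\end{equation}

We also fix smooth functions $\varphi_\gamma\ge0$ on $\Hy$ such that $\sum_\gamma\varphi_\gamma^2=1$ and $\varphi_{g\gamma}(gx)=\varphi_\gamma(x)$. We require that the derivatives of each order be bounded, and that $\varphi_\gamma\varphi_{\gamma'}=0$ unless $\gamma^{-1}\gamma'$ lies in a fixed finite set. To obtain them, take an equivariant partition of unity with compact supports on an invariant cocompact convex set, compose it with the nearest point projection, convolve with a radial bump function and normalize.

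In this section $\CA$ is a unital C$^*$-algebra with closed subspaces $\CA_g$, $g\in\Gamma$, each containing a unitary, such that $\CA_g\CA_h\subset\CA_{gh}$ and $\CA_g^*=\CA_{g^{-1}}$.

\begin{defn}
A \textbf{connection} over $\CA$ consists of unitaries $\theta_g(x)\in\CA_g$, smooth in $x\in\Hy$, and a smooth skew-adjoint $\CA_e$-valued 1-form $A$ on $\Hy$, such that
\[
\theta_{gh}(x)=\theta_g(hx)\theta_h(x),\qquad g^*A=\theta_gA\theta_g^*-d\theta_g\,\theta_g^*.
\]
A \textbf{boundary cocycle} over $\CA$ consists of unitaries $w_g(\xi)\in\CA_g$, norm continuous in $\xi\in\Sp$, such that
\[
w_{gh}(\xi)=w_g(\xi)w_h(g^{-1}\xi).
\]
\end{defn}

We denote by $F=dA+A\wedge A$ the curvature of a connection, and by $\nabla$ the covariant derivative on $\CA_e$-valued tensors. The \textbf{holonomy} of $g$ is the unitary $T\theta_g(o)$, where $T$ is the parallel transport of $d+A$ along the geodesic from $go$ to $o$.

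\begin{lem}\label{lem:bdry}
A connection with bounded curvature determines a boundary cocycle $w$ with the following properties.
\begin{enumerate}
\item Modulo any closed ideal that contains the values of $F$, each $w_g(\xi)$ equals the holonomy of $g$.
\item Suppose that $F$, $\nabla F$ and $\nabla^2F$ are bounded by $\eta\le1$. Then for $g\in B$ and integers $j\ge0$ there are smooth unitary functions $w_g^j:\Sp\to\CA_g$ such that $w_g^0$ is the holonomy of $g$ and
\begin{equation}\label{eq:zyg}
\|w_g-w_g^j\|_\infty\le C\eta e^{-j},\quad \|dw_g^j\|_\infty\le C\eta j,\quad \|\Delta w_g^j\|_\infty\le C\eta e^{j}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
For $z\in\Hy$, let $A^z$ be the flat connection whose parallel sections are $A$-parallel along the geodesics issuing from $z$. Let $c$ be the unit speed geodesic from $x$ to $z$, of length $L$. The first variation formula for parallel transport gives
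\[
(A^z-A)_x(X)=\int_0^L\frac{\sinh(L-s)}{\sinh L}\,F(\dot c(s),X(s))\,ds .
\]
Here $X(s)$ is the parallel translate of the tangent vector $X$, and the values of $F$ are transported back to $x$ along $c$. As $z\to\xi\in\Sp$, the forms $A^z$ converge locally uniformly to
\begin{equation}\label{eq:Axi}
A^\xi_x(X)=A_x(X)+\int_0^\infty e^{-s}F(\dot c(s),X(s))\,ds,
\end{equation}
where $c$ is now the ray from $x$ to $\xi$. The parallel transport $T^\xi(x',x)$ of $A^\xi$ from $x$ to $x'$ is therefore independent of the path. It is continuous in $\xi$, and $T^{g\xi}(gx',gx)=\theta_g(x')T^\xi(x',x)\theta_g(x)^*$. Hence $w_g(\xi):=T^\xi(o,go)\theta_g(o)$ is a boundary cocycle, and (1) follows from \eqref{eq:Axi}.

For (2), let $E$ be an $\CA_e$-valued tensor field and let $k$ be an orthonormal frame at $x$. Follow the geodesic $c$ tangent to the first vector of $k$ for time $s$. Let $E_s(k)$ be the components of $E$ at $c(s)$ in the parallel translate of $k$, transported back to $x$. If $Y$ is an infinitesimal rotation of the frame, then
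\[
YE_s=L_s(\nabla E)_s+L'_sE_s+\Big[\int_0^sL''_tF_t\,dt,\;E_s\Big].
\]
The three terms come from the motion of $c(s)$, from the rotation of the translated frame and from the variation of the transport. The scalar matrices $L_s,L'_s,L''_s$ are independent of $k$, and their entries are linear combinations of $1$, $\sinh s$ and $\cosh s$. Applying this formula to $F$ and $\nabla F$, we see that the derivatives of $F_s$ of order $m\le2$ are $O(\eta e^{ms})$.

Let $A^{\xi,j}$ be given by \eqref{eq:Axi} with the integral stopped at $s=j$. On the segments $[go,o]$, $g\in B$, we have $A^\xi-A^{\xi,j}=O(\eta e^{-j})$. The first and second derivatives of $A^{\xi,j}$ in $\xi$ are $O(\eta j)$ and $O(\eta e^j)$, respectively. Define $w_g^j(\xi)$ as the transport of $A^{\xi,j}$ along $[go,o]$, multiplied on the right by $\theta_g(o)$. Since $\eta^2j^2\le C\eta e^j$, Duhamel's formula gives \eqref{eq:zyg}.
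\end{proof}

The next lemma uses the usual passage from almost representations to almost flat bundles, cf.\ \cite{cgm}.

\begin{lem}\label{lem:almostflat}
Let $u_g\in\CA_g$, $g\in B$, be unitaries with $\df(u)\le\eta$. If $\eta$ is small enough, there are a boundary cocycle $w$ and functions $w^j_g$ satisfying \eqref{eq:zyg}, such that $w_g^0=u_g+O(\eta)$ for $g\in B$.
\end{lem}

\begin{proof}
Extend $u$ to $\Gamma$ by fixing a word in $B$ for each element. On every fixed finite set, $u$ is multiplicative up to $O(\eta)$. Consider the self-adjoint, finitely supported matrices
\[
P_0(x)_{\gamma,\gamma'}:=\tfrac12\varphi_\gamma(x)\varphi_{\gamma'}(x)\big(u_{\gamma^{-1}\gamma'}+u_{\gamma'^{-1}\gamma}^*\big).
\]
They satisfy $P_0(gx)=\lambda_gP_0(x)\lambda_g^*$, where $\lambda$ is the left translation of the indices. Let $\Omega\subset\Hy$ be an open set on which only finitely many $\varphi_\gamma$ are non-zero. We take it to contain the support of $\varphi_e$ and a closed ball that contains $Bo$.

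The column $\zeta_0:=(\varphi_\gamma u_\gamma^*)_\gamma$ satisfies $\zeta_0^*\zeta_0=1$ and $\zeta_0^*d\zeta_0=0$. On $\Omega$ we have $P_0=\zeta_0\zeta_0^*+O(\eta)$ in the $C^4$-norm. So the spectral projection $P(x)$ of $P_0(x)$ for $(1/2,\infty)$ is smooth on $\Omega$, and on $\Hy$ by equivariance. On $\Omega$, the column $\zeta_1:=P\zeta_0(\zeta_0^*P\zeta_0)^{-1/2}$ equals $\zeta_0+O(\eta)$ in the $C^4$-norm.

The columns $\zeta$ with $\zeta_\gamma\in\CA_{\gamma^{-1}}$, $\zeta^*\zeta=1$ and $\zeta\zeta^*=P(x)$ form a principal $\CU(\CA_e)$-bundle over $\Hy$. Choose a smooth section $\zeta$ that agrees with $\zeta_1$ on the above ball. Then $\theta_g(x):=\zeta(gx)^*\lambda_g\zeta(x)$ and $A:=\zeta^*d\zeta$ form a connection.

The norms of $F$, $\nabla F$ and $\nabla^2F$ are $\Gamma$-invariant and do not depend on the section. Computing them with $\zeta_1$, we find that they are $O(\eta)$. Finally, $A=O(\eta)$ on the ball, and $\theta_g(o)=u_g+O(\eta)$ for $g\in B$. Now apply Lemma \ref{lem:bdry}.
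\end{proof}

\section{Untwistings in the ultrapower}

\subsection{Lifting to the operator norm}\label{sec:lift}

In this section $\CA_g:=\ell^\infty(\mathbb N,M_g)$, and $\CA$ is the C$^*$-algebra generated by these spaces. Let $J_e$ be the kernel of $\CA_e\to N^\omega$, put $J_g:=J_eU_g$, and let $J$ be the closed ideal spanned by the $J_g$. The projections of $J_e$ contain an approximate unit for each finite subset of $J$. Tensor products of C$^*$-algebras are minimal.

\begin{lem}\label{lem:liftcocycle}
For every untwisting $u$ in $M^\omega$, there is a boundary cocycle $w$ over $\CA$ such that $w_g(\xi)$ represents $u_g$ for all $g$ and $\xi$.
\end{lem}

\begin{proof}
In the norm topology, the unitary group of a II$_1$ factor is connected and its $\pi_2$ vanishes. Its $\pi_1$ is $\R$, the loop $e^{2\pi itp}$ corresponding to $\tau(p)$. See \cite{ass,sch}. Consequently the Banach manifold $\CU(N^\omega)/\CU(N)$ is 2-connected. The group $\Gamma$ acts on it by $b\,\CU(N)\mapsto u_gbU_g^*\,\CU(N)$. The associated bundle over the 3-manifold $\Gamma\backslash\Hy$ has a section, which we may take smooth. As $\Hy$ is contractible, we obtain a smooth map $b:\Hy\to\CU(N^\omega)$ such that
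\[
\theta_g(x):=b(gx)^*u_gb(x)\in M_g .
\]
The pair $(\theta,b^*db)$ is a flat connection with holonomy $b(o)^*u_gb(o)$.

Regard $\theta$ as $\CA$-valued by means of constant sequences. Since $C^\infty(\Hy)$ is a nuclear Fr\'echet space, $b^*db$ lifts to a smooth skew-adjoint $\CA_e$-valued form. Average the translates of this lift under the affine action defined by $\theta$, using the weights $\varphi_\gamma^2$. This gives a connection over $\CA$ whose curvature takes values in $J$.

Let $r(x)$ be the normalization of $\sum_\gamma\varphi_\gamma(x)^2\gamma o$ in the hyperboloid model. The map $r:\Hy\to\Hy$ is smooth, equivariant and Lipschitz, and its image is relatively compact modulo $\Gamma$. Pulling back by $r$ makes the curvature bounded and replaces $b$ by $b\circ r$. Apply Lemma \ref{lem:bdry} (1), and conjugate by a unitary lift of $b(r(o))$.
\end{proof}

We need the path of representations that Kasparov \cite{ka} used for the Lorentz groups. Write $H:=L^2(\Sp)=\C\oplus H'$. Let $\sigma_0$ be the quasi-regular representation of $G$ on $H$, and let $\rho_0$ be the representation of $C(\Sp)$ by multiplication. A multiple of $\partial\Delta^{-1/2}$ identifies $H'$ unitarily with the square integrable $(1,0)$-forms. Let $\sigma'$ and $\rho'$ be the resulting covariant representations of $G$ and $C(\Sp)$ on $H'$. Fix $\xi_0\in\Sp$ and put
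\[
\sigma_1:=1\oplus\sigma',\qquad \rho_1(f):=f(\xi_0)\oplus\rho'(f).
\]

\begin{lem}\label{lem:compl}
The operators $\rho_1(f)-\rho_0(f)$ are compact. Moreover, $\sigma_0$ and $\sigma_1$ are joined by unitary representations $\sigma_t$ of $G$ on $H$ such that, for every $g\in G$, the difference $\sigma_t(g)-\sigma_0(g)$ is compact and norm continuous in $t\in[0,1]$.
\end{lem}

\begin{proof}
The first statement holds because $\partial\Delta^{-1/2}$ is a pseudodifferential operator of order zero.

For $0<t<1$, let $\sigma_t$ be the complementary series, realized on $H$ through the basis of spherical harmonics $Y_l^m$ \cite{nai}. The rotation group acts in the same way for all $t\in[0,1]$. The translations along the polar axis have the generator
\[
Y_l^m\mapsto c_{l+1}^m\sqrt{(l+1)^2-t^2}\;Y_{l+1}^m-c_l^m\sqrt{l^2-t^2}\;Y_{l-1}^m,\qquad c_l^m=\sqrt{\frac{l^2-m^2}{4l^2-1}},
\]
where the last term is absent for $l=|m|$. This formula is also valid at $t=0$ and $t=1$. Now $t\mapsto(\sqrt{l^2-t^2}-l)_{l\ge1}$ is a continuous map from $[0,1]$ to $c_0$. So the generators differ by compact operators that depend continuously on $t$. Duhamel's formula and the Cartan decomposition of $G$ complete the proof.
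\end{proof}

\begin{prop}\label{prop:lift}
Let $u$ be an untwisting in $M^\omega$ and let $\varepsilon>0$. Then $(u_g)_{g\in B}$ is represented by a sequence of approximate untwistings in $M$ of defect at most $\varepsilon$.
\end{prop}

\begin{proof}
We may discard any set of indices that does not belong to $\omega$. It suffices to obtain defect $O(\varepsilon)$ for small $\varepsilon$, and we write $\approx$ for equality up to $O(\varepsilon)$. Take $w$ from Lemma \ref{lem:liftcocycle} and put $\hat u_g:=w_g(\xi_0)$.

\emph{Step 1: correction after adding a representation.}
Let $\rho_t:=(1-t)\rho_0+t\rho_1$ and
\[
\Pi_t(g):=(\id\otimes\rho_t)(w_g)\,(1\otimes\sigma_t(g))\in\CA_g\otimes\mathcal B(H).
\]
Then $\Pi_0$ is a unitary representation of $\Gamma$, and $\Pi_1=\hat u\oplus\Pi'$, where $\Pi'$ is a unitary representation. Moreover, $\Pi_t(g)\equiv\hat u_g\otimes\sigma_t(g)$ modulo $J\otimes\mathcal B(H)$. So the failures of $\Pi_t$ to be unitary and multiplicative are continuous functions $[0,1]\to J\otimes\mathcal B(H)$ that vanish at $t=0$.

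Let $a\in J_e$ run through an approximate unit of $J$ that is quasi-central for $\CA$. As in \cite{ch}, the formula $f\otimes x\mapsto(f(1-a)x)_a$ defines a $*$-homomorphism from $C[0,1]\otimes\CA\otimes\mathcal B(H)$ to the bounded nets modulo null nets. It annihilates the functions just mentioned. Choose a fine subdivision $(t_i)$ of $[0,1]$, with piecewise linear partition of unity $(f_i)$. For $a$ large enough,
\[
\Pi(g):=\sum_if_i(1-a)\Pi_{t_i}(g),\qquad g\in B,
\]
is unitary and multiplicative up to $\varepsilon$.

If $t_i<1$, then $f_i(1-a)\in J_e$. By Lemma \ref{lem:compl}, it follows that
\[
k_g:=\Pi(g)-\Pi_1(g)\in J_g\otimes\mathcal K(H).
\]
After changing $\Pi$ by at most $\varepsilon$, we may assume that all $k_g$ are supported on both sides by $q\otimes(1\oplus P)$. Here $q\in J_e$ is a projection and $P$ is a finite rank projection on $H'$.

\emph{Step 2: small wandering projections.}
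Let $x_1,\dots,x_k\in M$ be unitaries of non-trivial degree, let $0<\delta<1$, and put $\lambda=\delta^2/4k$. By Theorem \ref{thm:popa}, there is a projection $p_0\in N$ of trace $\lambda$ with $\|p_0x_ip_0\|_2^2\le2\lambda^2$ for all $i$. The spectral projection of $\sum_i|p_0x_ip_0|^2\in N$ for $(\delta^2,\infty)$ has trace at most $\lambda/2$. Removing it from $p_0$ leaves a projection $p_1$ with $\|p_1x_ip_1\|\le\delta$ and $\tau(p_1)\ge\lambda/2$. This lower bound does not depend on the $x_i$.

We apply this in each coordinate, and use that projections in $J_e$ have traces tending to $0$ along $\omega$. We obtain the following statement. Suppose that we are given $\delta>0$, a finite set $\Phi\subset\Gamma$, a finite set $E\subset J$, a projection $q'\in J_e$ and a finite rank projection $P'$ on $H'$. Then there is a row $z\in J_e\otimes\mathcal K(H',\C)$ such that $z^*z=q'\otimes P'$ and
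\begin{equation}\label{eq:wander}
\|z^*\hat u_\gamma^*\hat u_{\gamma'}z\|\le\delta\quad(\gamma\ne\gamma'\text{ in }\Phi),\qquad \|jz\|\le\delta\quad(j\in E).
\end{equation}
Indeed, intersect $p_1$ with the complement of a projection of $J_e$ that supports $E$ on the right up to $\delta$. For $\omega$-almost all indices, what remains has trace larger than $\operatorname{rank}(P')\,\tau(q')$.

\emph{Step 3: absorbing $\Pi'$.}
Take $m_\gamma$ as in \eqref{eq:amen} with $\delta=\varepsilon$. Let $\Phi$ be a finite set that contains $g\gamma$ whenever $g\in B$ and $m_\gamma\ne0$. The column
\[
W:=\big(\Pi'(\gamma)^*\rho'(m_\gamma)\big)_{\gamma\in\Phi}
\]
is an isometry, and the entries of $W(q\otimes P)$ lie in $J\otimes\mathcal K(H')$. Choose $q'$ and $P'$ such that $(q'\otimes P')W(q\otimes P)\approx W(q\otimes P)$. Let $E$ consist of the elements $q\hat u_\gamma$ and $\hat u_g\hat u_\gamma-\hat u_{g\gamma}$, for $g\in B$ and $\gamma\in\Phi$. Take $z$ as in \eqref{eq:wander} with $\delta=\varepsilon/|\Phi|$.

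The row $Z:=(\hat u_\gamma z)_{\gamma\in\Phi}$ satisfies $Z^*Z\approx\operatorname{diag}(q'\otimes P')$. Hence the element
\[
\Theta:=ZW=\sum_\gamma\hat u_\gamma z\,\Pi'(\gamma)^*\rho'(m_\gamma),
\]
which has degree $e$, satisfies $\|\Theta\|\le2$, $q\Theta\approx0$ and $\Theta^*\Theta(q\otimes P)\approx q\otimes P$. Furthermore, for $g\in B$,
\[
\hat u_g\Theta\approx\sum_\gamma\hat u_{g\gamma}z\,\Pi'(g\gamma)^*\rho'(m_\gamma\circ g^{-1})\,\Pi'(g)\approx\Theta\,\Pi'(g),
\]
where the last step uses \eqref{eq:amen} and the bound on $Z$.

Thus the row $V:=(1,\Theta)$ satisfies
\[
\hat u_gV\approx V\Pi_1(g),\qquad V^*\hat u_g\approx\Pi_1(g)V^*,\qquad kV^*Vk'\approx kk'
\]
for $k,k'$ among the $k_g$ and their adjoints. Put $\tilde u_g:=\hat u_g+Vk_gV^*\in\hat u_g+J_g$. For $(g,h)\in B^{(2)}$ we get
\begin{align*}
\tilde u_g\tilde u_h&\approx\hat u_g\hat u_h+V\big(\Pi(g)\Pi(h)-\Pi_1(g)\Pi_1(h)\big)V^*\\
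&\approx\hat u_g\hat u_h+V\big(k_{gh}+((\hat u_{gh}-\hat u_g\hat u_h)\oplus0)\big)V^*=\tilde u_{gh}.
\end{align*}
In the same way, $\tilde u_g^*\tilde u_g\approx1\approx\tilde u_g\tilde u_g^*$. The unitary parts of the $\tilde u_g$ are the required representatives.
\end{proof}

\begin{rem}
Lifting along the trace-kernel ideal by an absorption argument is the strategy of Schafhauser's proof of the quasidiagonality theorem \cite{sc}. That proof relies on nuclearity. Here its place is taken by Lemma \ref{lem:compl} and the amenability of the boundary action.
\end{rem}

\subsection{The defect as a cup product}\label{sec:cup}

For 1-forms $\mu,\mu'$ on $\Sp$ with values in a C$^*$-algebra, put
\[
\ip{\mu}{\mu'}:=\int_{\Sp}\mu\wedge\star\mu',\qquad \rc{\mu}^2:=\max\big(\|\ip{\mu}{\mu^*}\|,\|\ip{\mu^*}{\mu}\|\big).
\]
The pairing is bilinear and $\|\ip{\mu}{\mu'}\|\le\rc{\mu}\rc{\mu'}$. It is invariant under $G$, because the Hodge star on 1-forms is conformally invariant in dimension two.

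Let $\nu$ be the round probability measure and $\nu_g:=g_*\nu$. There is a unique smooth exact real 1-form $\beta_g$ such that
\begin{equation}\label{eq:beta}
\ip{\beta_g}{df}=\nu_g(f)-\nu(f),\qquad f\in C^\infty(\Sp).
\end{equation}

\begin{notat}
Let $Q$ be as in Section \ref{sec:noise}, and let $u$ be an approximate untwisting with $u_g\in QU_g$. We let $g\in B$ act on $Q$ by $\Ad u_g$, and on $Q\otimes Q^{op}$ by $\Ad u_g$ in both legs. On functions and forms with values in these algebras, $g$ acts in addition by push-forward. For a family $(x_g)_{g\in B}$ of such objects and $(g,h)\in B^{(2)}$, we write
\[
Dx(g,h):=x_g+gx_h-x_{gh},\qquad y(g,h):=u_gu_hu_{gh}^*-1 .
\]
The arguments $(g,h)$ will often be omitted. By uniqueness in \eqref{eq:beta}, $D\beta=0$.
\end{notat}

\begin{lem}\label{lem:cup}
Suppose that $\df(u)\le\eta$, with $\eta$ small, and that $\fl(u)=0$. Then there are skew-adjoint elements $c_g\in Q$ and continuous skew-adjoint $Q$-valued 1-forms $\mu_g$, $g\in B$, such that
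\[
c_g=O(\eta),\qquad\tau(\mu_g)=0,\qquad\|\mu_g\|_\infty=O(\eta^{7/10}),\qquad\rc{D\mu}=O(\eta^{23/20}),
\]
and
\begin{equation}\label{eq:cup}
y=\tfrac12\big(\ip{\beta_g}{g\mu_h}-\ip{\mu_g}{g\beta_h}\big)-Dc+O(\eta^{23/20}).
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:almostflat} with $\CA_g=QU_g$. Put $a_g:=w_gu_g^*-1$ and $a_g^j:=w_g^ju_g^*-1$. These functions are $O(\eta)$, and they are skew-adjoint up to $O(\eta^2)$. Let $\ell:=\lceil\eta^{-3/10}\rceil$ and
\[
\mu'_g:=\frac1\ell\sum_{\ell<j\le2\ell}da_g^j .
\]
By \eqref{eq:zyg}, $\|\mu'_g\|_\infty=O(\ell\eta)$.

We first estimate $D\mu'$. Let $\psi_j:=w_g^j\,(w_h^j\circ g^{-1})-w_{gh}^j$. The cocycle identity, the bounds \eqref{eq:zyg} and the conformal covariance of $\Delta$ give $\psi_j=O(\eta e^{-j})$ and $\Delta\psi_j=O(\eta e^j)$. Integrating by parts so that $\Delta$ falls on the smaller index, we find
\[
\|\ip{d\psi_i}{d\psi_j^*}\|+\|\ip{d\psi_i^*}{d\psi_j}\|\le C\eta^2e^{-|i-j|}.
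\]
By the Leibniz rule, $(d\psi_j)u_{gh}^*=D(da^j)+O(j\eta^2)$ uniformly on $\Sp$. Averaging over $j$ yields
\[
\rc{D\mu'}=O(\eta\ell^{-1/2}+\ell\eta^2)=O(\eta^{23/20}).
\]
Let $\mu_g$ be the skew-adjoint part of $\mu'_g-\tau(\mu'_g)$. It satisfies the same bounds.

The cocycle identity for $w$ reads $1+a_{gh}=(1+a_g)(1+ga_h)(1+y)$. So $y=-Da+O(\eta^2)$. Integrate this against $\nu$, and note that $g(\nu(a_h))=\nu_g(ga_h)$. We obtain
\begin{align*}
y&=(\nu_g-\nu)(ga_h)-D(\nu(a))+O(\eta^2)\\
&=\ip{\beta_g}{g\mu'_h}-D(\nu(a))+O(\eta^2),
\end{align*}
by \eqref{eq:beta} and because $e^{-\ell}=O(\eta)$. By \eqref{eq:beta} again, taking skew-adjoint parts on the right only changes it by $O(\eta^2)$.

Since $\fl(u)=0$, the function $\tau(\log(1+y))=\tau(y)+O(\eta^2)$ is the coboundary of an imaginary function on $B$. By finite-dimensionality, the latter can be taken to be $O(\eta)$. Subtracting the trace from the last display and adding this expression for $\tau(y)$, we get
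\[
y=\ip{\beta_g}{g\mu_h}+Dc'+O(\eta^2)
\]
with skew-adjoint $c'_g=O(\eta)$.

Finally, $c''_g:=\ip{\beta_g}{\mu_g}$ is skew-adjoint, and it is $O(\eta)$ by \eqref{eq:beta}. From $D\beta=0$ and the bound on $D\mu$,
\[
Dc''=-\ip{\beta_g}{g\mu_h}-\ip{\mu_g}{g\beta_h}+O(\eta^{23/20}).
\]
Thus \eqref{eq:cup} holds with $c:=\frac12c''-c'$.
\end{proof}

\subsection{Removing the defect}\label{sec:nash}

\begin{prop}\label{prop:nash}
There is $\eta_0>0$, depending only on $\Gamma$ and $B$, with the following property. Let $u$ be an approximate untwisting in $M^\omega$ with $\df(u)\le\eta\le\eta_0$ and $\fl(u)=0$. Then there is an untwisting $u'$ in $M^\omega$ such that $\|u'_g-u_g\|\le C\eta^{1/10}$ for $g\in B$.
\end{prop}

\begin{proof}
It suffices to find, within distance $C\eta^{1/10}$ of $u$, an approximate untwisting of flux zero and defect at most $\eta/2$. Iteration then gives a norm convergent sequence.

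Choose $Q$ with $u_g\in QU_g$, and let $S_a$ and $Q_t$ be as in Section \ref{sec:noise}. Put $s:=\eta^{1/10}$ and $\varepsilon:=1/n$, where $n\ge\eta^{-3}$ is an integer. We modify $u$ in $n$ steps, one for each interval $I=[t,t+\varepsilon]$ with $t=k\varepsilon$, $0\le k<n$.

\emph{The perturbation on $I$.}
Assume that the current family, still denoted by $u$, satisfies $u_g\in Q_tU_g$, $\df(u)\le2\eta$ and $\fl(u)=0$. Let $w$, $\mu$ and $c$ be given by Lemmas \ref{lem:almostflat} and \ref{lem:cup}, applied with $Q_t$ and $2\eta$. Let $(e_i)$ be an orthonormal basis of the real square integrable 1-forms on $\Sp$. Consider the unitary functions
\[
W_\gamma:=w_\gamma U_\gamma^*\otimes U_\gamma w_\gamma^*:\Sp\to Q_t\otimes Q_t^{op}.
\]
For a finitely supported family $\Theta=(\Theta_\gamma)_{\gamma\in\Gamma}$ of continuous 1-forms with values in $Q_t\otimes Q_t^{op}$, define
\[
R(\Theta)_{(\gamma,i)}:=\ip{\Theta_\gamma W_\gamma}{\gamma e_i},\qquad X(\Theta):=R(\Theta)\#S(I).
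\]
For each $\gamma$ the push-forwards $\gamma e_i$ form an orthonormal basis. So Parseval's identity gives
\begin{equation}\label{eq:gram}
\sum_aR(\Theta)_aR(\Theta')_a^*=\sum_\gamma\ip{\Theta_\gamma}{\Theta_\gamma'^*}.
\end{equation}
Note that $W_\gamma(\xi)\#S_{(\gamma,i)}=w_\gamma(\xi)S_iw_\gamma(\xi)^*$ and $w_{g\gamma}(g\xi)=w_g(g\xi)w_\gamma(\xi)$. Therefore, for $g\in B$,
\begin{equation}\label{eq:cov}
u_gX(\Theta)u_g^*=X(\Theta'),\qquad \Theta'_{g\gamma}:=(g\Theta_\gamma)\,(u_gw_g^*\otimes w_gu_g^*).
\end{equation}

Take $m_\gamma$ as in \eqref{eq:amen} with $\delta=\eta$, and write $m\Xi$ for the family $(m_\gamma\Xi)_\gamma$. Put
\[
\Xi_g:=s\beta_g-\frac1{2s}(\mu_g\otimes1-1\otimes\mu_g),\qquad X_g:=X(m\Xi_g).
\]
Both $\Xi_g$ and $W_\gamma$ are fixed by $x\otimes x'\mapsto x'^*\otimes x^*$, so $X_g$ is self-adjoint. We define the next family by
\[
u_g^+:=\exp(iX_g+\varepsilon c_g)\,u_g\in Q_{t+\varepsilon}U_g .
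\]

\emph{Linear and quadratic terms.}
By Lemma \ref{lem:cup}, $\|\Xi_g\|_\infty=O(s)$ and $\rc{D\Xi}=O(\eta^{21/20})$. The last factor in \eqref{eq:cov} is $1+O(\eta)$. Together with \eqref{eq:amen} and \eqref{eq:gram}, this shows that
\begin{equation}\label{eq:cov2}
u_gX_hu_g^*=X(m\,g\Xi_h)+R'\#S(I),\qquad\|R'\|=O(s\eta).
\end{equation}
Consequently
\begin{equation}\label{eq:lin}
X_g+u_gX_hu_g^*-(1+y)X_{gh}(1+y)^*=R''\#S(I),\qquad\|R''\|=O(\eta^{21/20}).
\end{equation}

Next, $\mu$ is skew-adjoint and of trace zero, and $s^{-2}\|\mu\|_\infty^2=O(\eta^{6/5})$. Hence
\[
(\id\otimes\tau)\ip{\Xi_g}{(g\Xi_h)^*}=s^2\ip{\beta_g}{g\beta_h}+\tfrac12\ip{\beta_g}{g\mu_h}-\tfrac12\ip{\mu_g}{g\beta_h}+O(\eta^{6/5}).
\]
If we exchange $\Xi_g$ and $g\Xi_h$, the first term stays the same and the next two change sign. Write $\equiv$ for equality modulo a noise on $I$ of size $O(\varepsilon)$. By Lemma \ref{lem:noise} (2), \eqref{eq:gram}, \eqref{eq:cov2} and \eqref{eq:cup},
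\begin{equation}\label{eq:quad}
\tfrac12[X_g,u_gX_hu_g^*]\equiv\varepsilon(y+Dc)+O(\varepsilon\eta^{23/20}).
\end{equation}

\emph{The new defect.}
We have $1+y^+=e^{Z_1}e^{Z_2}e^{-Z_3}(1+y)$, where
\begin{gather*}
Z_1=iX_g+\varepsilon c_g,\qquad Z_2=u_g(iX_h+\varepsilon c_h)u_g^*,\\
Z_3=(1+y)(iX_{gh}+\varepsilon c_{gh})(1+y)^*.
\end{gather*}
These elements are $O(\varepsilon^{1/2})$. With $Z:=Z_1+Z_2-Z_3$, Taylor's formula gives
\[
e^{Z_1}e^{Z_2}e^{-Z_3}=1+Z+\tfrac12[Z_1,Z_2]+\tfrac12Z^2-\tfrac12[Z,Z_3]+O(\varepsilon^{3/2}).
\]
By \eqref{eq:lin}, $Z=iR''\#S(I)+\varepsilon Dc+O(\varepsilon\eta^2)$. Recall that $\varepsilon^{1/2}\le\eta^{3/2}$. Lemma \ref{lem:noise} (2) then shows that $Z^2\equiv O(\varepsilon\eta^{21/20})$ and $[Z,Z_3]\equiv O(\varepsilon\eta^{21/20})$. By \eqref{eq:quad},
\[
\tfrac12[Z_1,Z_2]\equiv-\varepsilon(y+Dc)+O(\varepsilon\eta^{21/20}).
\]
The terms $\varepsilon Dc$ cancel, and we arrive at
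\begin{equation}\label{eq:rec}
y^+=(1-\varepsilon)y+\mathcal N_I+O(\varepsilon\eta^{21/20}),
\end{equation}
where $\mathcal N_I$ is a noise on $I$ of size $O(\varepsilon^{1/2}\eta^{21/20})$.

\emph{Conclusion.}
Iterate \eqref{eq:rec}. The noises live on non-overlapping intervals. Their sum, weighted by powers of $1-\varepsilon$, is therefore a noise of size $O(\eta^{21/20})$. By Lemma \ref{lem:noise} (1), the defect after $k\le n$ steps is at most
\[
(1-\varepsilon)^k\eta+C\eta^{21/20}.
\]
If $\eta_0$ is small, this is less than $2\eta$ for every $k$, and less than $\eta/2$ for $k=n$. Each step moves $u$ along a smooth path of length $O(\varepsilon^{1/2})$, so the flux remains zero. This justifies the assumptions made at the beginning of each step.

Finally, $(u_g^+-u_g)U_g^*$ is the sum of a noise on $I$ of size $O(\varepsilon^{1/2}s)$ and a term $O(\varepsilon s^2)$. By Lemma \ref{lem:noise} (1), the total displacement is $O(s)$.
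\end{proof}

\begin{rem}
The idea of absorbing an error in the quadratic term of an oscillating perturbation goes back to Nash \cite{nash}. In subfactor theory, C\'aceres \cite{ca} solves the equation $E_N(p)=\lambda1$ by means of a second variation and a dimension count, which needs more unknowns than equations. In our setting, Lemma \ref{lem:cup} takes the place of such a count.
\end{rem}

\section{Vanishing cohomology}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Lemma \ref{lem:induce} (1), we may pass to subgroups of finite index. By Selberg's lemma, we may thus assume that $\Gamma$ is torsion-free and contained in $\mathrm{PSL}_2(\C)$. By a theorem of Brooks \cite{br}, a convex cocompact group of this kind has a quasiconformal deformation that is contained in a cocompact lattice. By Agol's virtual fibering theorem \cite{ag}, the lattice has a finite index subgroup of the form $\pi_1(\Sigma)\rtimes\mathbb Z$, with $\Sigma$ a closed surface. The commutator subgroup of $\pi_1(\Sigma)$ is free and normal, and the quotient is metabelian.

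We may therefore also assume that $\Gamma$ has a free normal subgroup with amenable quotient. By Lemma \ref{lem:induce} (2) and Proposition \ref{prop:lift}, every free cocycle action of $\Gamma$ has approximate untwistings of arbitrarily small defect, on every non-zero projection. We use them to adjust the flux.

\begin{lem}\label{lem:adjust}
For every $0<\varepsilon<1/10$ there is a constant $C_\varepsilon$ with the following property. Let $f\in H^2(\Gamma,\R)$ and let $r\in N$ be a projection with $\tau(r)\ge C_\varepsilon|f|$. Then there is an approximate untwisting on a subprojection of $r$, possibly zero, with defect at most $\varepsilon$ and flux $f$.
\end{lem}

\begin{proof}
Choose $b>0$ such that every class of norm $b$ is represented by a normalized real 2-cocycle $\kappa$ on $\Gamma$ with $|\kappa|\le\varepsilon/2$ on $B^{(2)}$. Put $C_\varepsilon:=2/b$.

If $f\ne0$, take such a $\kappa$ in the class $bf/|f|$, and a projection $p\le r$ of trace $|f|/b$. The free cocycle action $(\alpha,e^{-i\kappa}v)$ has approximate untwistings on $p$ of arbitrarily small defect. In $M$, they correspond to families $u$ for which $u_gu_hu_{gh}^*$ is arbitrarily close to $e^{i\kappa(g,h)}p$. So we can arrange that $\df(u)\le\varepsilon$ and $|f-\fl(u)|\le|f|/2$.

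Repeat with $f-\fl(u)$ and $r-p$, and so on. The traces of the projections that we use add up to at most $2|f|/b$. The orthogonal sum of all these families has flux $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
An orthogonal sum of untwistings is an untwisting. By a maximality argument, it is enough to find an untwisting on a non-zero subprojection of any given non-zero projection $r\in N$.

Let $\eta_k:=2^{-k}\min(\eta_0,1/20)$. We construct projections $0\neq p_0\le p_1\le\dots$ in $N$, all strictly smaller than $r$, and approximate untwistings $u^k$ on $p_k$ such that
\begin{equation}\label{eq:final}
\df(u^k)\le\eta_k,\qquad\fl(u^k)=0,\qquad\|u^{k+1}_g-u_g^k\|_2\le C\eta_k^{1/10}.
\end{equation}

To begin, take an approximate untwisting of very small defect on a non-zero proper subprojection of $r$. Its flux is small by \eqref{eq:flux}. We cancel the flux by adding an orthogonal summand of small trace from Lemma \ref{lem:adjust}. This gives $u^0$.

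Suppose that $u^k$ is given. Apply Proposition \ref{prop:nash} to the inclusion $p_kNp_k\subset p_kMp_k$. We get an untwisting $u'$ in $(p_kMp_k)^\omega$ within $C\eta_k^{1/10}$ of $u^k$. By Proposition \ref{prop:lift}, $u'$ is represented by approximate untwistings $u'(n)$ on $p_k$ of defect at most $\eta_{k+1}$. Since $u'$ is multiplicative, \eqref{eq:flux} gives $\lim_\omega\fl(u'(n))=0$. We also have $\lim_\omega\|u'_g(n)-u^k_g\|_2\le C\eta_k^{1/10}$.

So we can choose $n$ such that $\|u'_g(n)-u_g^k\|_2\le2C\eta_k^{1/10}$ for $g\in B$, and
\[
C_{\eta_{k+1}}|\fl(u'(n))|<\min\big(\eta_k,\tau(r-p_k)\big).
\]
Lemma \ref{lem:adjust} provides an approximate untwisting of defect at most $\eta_{k+1}$ and flux $-\fl(u'(n))$, on a proper subprojection of $r-p_k$ of trace less than $\eta_k$. Let $u^{k+1}$ be its sum with $u'(n)$. Then \eqref{eq:final} holds, with a constant independent of $k$.

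By \eqref{eq:final}, for each $g\in B$ the contractions $u_g^k\in M_g$ converge in $\|\cdot\|_2$ to some $u_g\in M_g$. The $u_g$ are unitaries of $pMp$, where $p:=\sup_kp_k\le r$, and $u_gu_h=u_{gh}$ for $(g,h)\in B^{(2)}$. These relations present $\Gamma$, so $u$ extends to an untwisting on $p$.
\end{proof}

\end{document}
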